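\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\def\ke{{K\"{a}hler-Einstein }}
\def\wpn{{Weil-Petersson }}
\def\X{{\cal X}}
\def\O{{\cal O}}
\def\ddb{i\partial\bar{\partial}}
\def\pf{\noindent{\bf Proof:} }
\def\qed{\hfill\rule{2.1mm}{2.1mm}\medskip}

\begin{document}
\title{{\bf Degeneration of \ke Manifolds:}\\
{\Large {\bf Positivity along the Boundary and Shafarevich Finiteness}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the pluricanonical direct images of a generically smooth stable family remain ample on a non-isotrivial complete curve inside the degeneration locus, provided the boundary divisors containing the curve cross normally and have non-negative degree on it. The proof uses the \ke metrics of the nearby smooth fibres. It follows that the boundary has a negative normal direction along every non-isotrivial complete curve of maximal degenerations. We deduce that Shafarevich finiteness holds, in every dimension, for families of canonically polarized manifolds with one maximally degenerate fibre. More generally, a non-trivial deformation of a family over a fixed curve changes the source of every log canonical centre of every limit fibre.
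\end{abstract}

\section{Introduction}
A projective manifold with ample canonical bundle carries a unique \ke metric with Ricci curvature $-1$ (\cite{Au,Yau}), and a degenerating family of such manifolds has a unique stable limit (\cite{K2}). Yau proposed that the metrics should see the algebraic geometry of the degeneration. Tian \cite{Ti} and Leung and Lu \cite{LL} studied normal crossing limits. Ruan \cite{Ru} described the metrics along toroidal degenerations and estimated the \wpn metric there. General stable limits were treated in \cite{BG,So,SSW,DGG}. These works mostly use the algebraic limit to control the metrics. Here we go in the other direction, and use the degenerating metrics to prove algebraic theorems about the limits.

Let $\pi:\X\rightarrow B$ be a stable family (see section 2), and let $E=\pi_*\omega_{\X/B}^{[m]}$ with $m$ large and divisible. Over a complete curve, $E$ is nef (\cite{Fu}). If the family is not isotrivial and its general fibre is smooth, or only klt, then $E$ is also big (\cite{K0,KP}). This can fail when the general fibre is not klt (\cite{KP}). For example, if every fibre is a nodal curve, the residue at a node gives a quotient of $E$ of degree zero. Our first theorem (proved in section 5) shows that for smoothable fibres such a failure is always accounted for by the normal bundle of the boundary.

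\begin{theorem}
\label{ample}
Let $\pi:\X\rightarrow B$ be a stable family over a projective manifold, smooth over the complement of a reduced divisor $D$. Let $\gamma:T\rightarrow B$ be a morphism from a smooth projective curve over which the family is not isotrivial. Let $D_1,\dots,D_k$ be the components of $D$ that contain $\gamma(T)$, and assume that their union has simple normal crossings along $\gamma(T)$. If
\[
\deg\gamma^*\O(D_i)\geq 0\quad\mbox{for }1\leq i\leq k,
\]
then $\gamma^*E$ is ample. In particular the relative canonical divisor of $\X\times_BT\rightarrow T$ is ample.
\end{theorem}

No assumption is made on the singularities of the fibres over $T$, or on the other components of $D$. The theorem applies, for instance, to every smooth fibre $T$ of a fibred surface $B$ along whose fibres the family varies. So ampleness of $E$, an open condition, is also preserved under specialization of the base curve.

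Each log canonical centre of a stable variety has a {\bf source} $(S,\Delta)$, a pair defined up to crepant birational equivalence (\cite{K1}, recalled in section 2). The sources of a simple normal crossing variety are its closed strata with their natural boundaries. We call a stable variety {\bf maximally degenerate} if one of its sources is a point. Singular stable curves, stable surfaces with a cusp or a normal crossing triple point, and toroidal limits with a zero-dimensional stratum are examples. In the last case, the nearby \ke metrics collapse along a real torus of half the dimension (\cite{Ru}).

\begin{theorem}
\label{negative}
Let $\pi$, $\gamma$ and $D_1,\dots,D_k$ be as in theorem \ref{ample}, without the assumption on degrees. If the fibres over $T$ are maximally degenerate, then $\deg\gamma^*\O(D_i)<0$ for some $i$. The same holds if uncountably many fibres over $T$ have a source crepant birational to one fixed pair.
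\end{theorem}

For curves this reflects Arakelov's theorem \cite{Ar} that sections of a non-isotrivial family have negative self-intersection, because the normal bundle of the boundary of $\overline{\cal M}_g$ is the product of the tangent lines at the node. In higher dimensions no such description of the normal bundle is available in general.

Our main application is to the problem of Shafarevich. Fix a smooth connected curve $\Gamma$ with smooth compactification $\bar\Gamma$. Parshin and Arakelov \cite{Pa,Ar} proved that $\Gamma$ carries only finitely many non-isotrivial smooth families of curves of given genus $g\geq2$. For canonically polarized manifolds of higher dimension the families are still bounded (\cite{BV,KL}), but they can move, as products show. The problem is to find conditions under which they are rigid. Viehweg and Zuo \cite{VZ} and Kov\'{a}cs \cite{Kov} gave a cohomological criterion, the non-vanishing of the top iterated Kodaira-Spencer class (see also \cite{Pat}). For Calabi-Yau families there are Hodge-theoretic criteria in terms of one degenerate fibre, such as maximally unipotent monodromy (\cite{LTYZ,Zh,SYZ}). Finiteness when smooth fibres are prescribed is proved in \cite{JSZ,JLSZ}. In section 6 we prove that a single source is enough, with no hypothesis on periods or monodromy.

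\begin{theorem}
\label{rigid}
Let $\X\rightarrow\Gamma\times T$ be a smooth family of canonically polarized manifolds, where $T$ is a smooth connected curve. Write $\X_s\rightarrow\Gamma$ for the family at $s\in T$. Fix $o\in\bar\Gamma$ and a pair $(S,\Delta)$. Suppose that for uncountably many $s$ the stable limit of $\X_s$ at $o$ has a source crepant birational to $(S,\Delta)$. Then all the families $\X_s\rightarrow\Gamma$ are isomorphic.
\end{theorem}

\begin{theorem}
\label{finite}
Consider smooth families over $\Gamma$ of canonically polarized manifolds with given dimension $n\geq1$ and given volume $K^n$, up to isomorphism.

(1) Only finitely many of them have a maximally degenerate stable limit.

(2) Fix $o\in\bar\Gamma$ and a pair $(S,\Delta)$ such that $\dim S\leq1$ or $K_S+\Delta$ is big. Only finitely many of them have a stable limit at $o$ with a source crepant birational to $(S,\Delta)$.
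\end{theorem}

Thus a family with a simple normal crossing stable limit is determined, up to finitely many choices, by any one stratum of that limit. The stratum is given only as an abstract pair, without its normal bundle or any other information on how it is embedded. For $n\leq2$ the restriction on $(S,\Delta)$ in (2) is satisfied by every source. When $o\in\Gamma$ the only source is the fibre itself, and we recover pointed finiteness as in \cite{JLSZ}; the new case is that of a degenerate limit. An example in section 6 shows that (1) fails when ``a source is a point'' is replaced by ``a source has dimension $e$'', for every $e>0$.

The proof of theorem \ref{ample} has three steps. In section 3 we show that at distance $r$ from $D$ the \ke metric has diameter at most $C\sqrt{\log(1/r)}$. In section 4 we combine this with the formulas of Schumacher and Berndtsson, to show that the curvature of $E$ is at least $\exp(-C\sqrt{\log(1/r)})$ times the \wpn form. In section 5 we use the degree assumption to push $T$ off the boundary by a distance $r$. This can be done only locally on $T$, and the mismatch between the local pieces changes degrees by $O(r^{1/4})$. The positivity tends to zero with $r$, but more slowly than any power of $r$, so it exceeds the error.

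\medskip
\noindent{\bf Note on notation:} All varieties are complex. The letters $C$ and $c$ denote positive constants that may change from line to line, and $a\sim b$ means $ca\leq b\leq Ca$. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $\mathbb D$ is the unit disc.

\section{Stable degenerations}
This section collects the algebraic facts that we need. Its main point is that a source which does not move obstructs the ampleness of $E$.

\subsection{Stable families}
A {\bf stable variety} is a projective semi-log canonical (slc) variety with ample canonical divisor. A {\bf stable family} over a smooth base is a flat projective morphism $\pi:\X\rightarrow B$ with stable fibres $X_b$, such that $K_{\X/B}$ is $\mathbb Q$-Cartier. We take $m\geq2$ so large and divisible that $L=\omega_{\X/B}^{[m]}$ is a relatively very ample line bundle without higher cohomology on the fibres. Then $E=\pi_*L$ is a vector bundle whose formation commutes with base change. We use the following results.

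\medskip
(F1) Stable varieties of dimension $n$ and given volume form a proper Deligne-Mumford stack $\overline{\cal M}$ with projective coarse space $\overline M$ (\cite{K2}). The scheme of isomorphisms between two stable families is finite and unramified over the base. In particular, a smooth family over a punctured curve extends uniquely to a stable family after a finite base change. The new fibre is its {\bf stable limit}.

(F2) Fibre products of stable families are stable. If $B$ is smooth and $H$ is a smooth divisor in an open subset of $B$, then $(\X,\pi^*H)$ is slc over that subset (\cite[Chapter 4]{K2}). Hence every non-klt centre of $\X$ dominates $B$, and $\X$ is normal and klt when the general fibre is smooth.

(F3) Let $\lambda=\langle L,\dots,L\rangle$ be the Deligne pairing of $n+1$ copies of $L$. It is a line bundle on $B$ with first Chern class $\pi_*c_1(L)^{n+1}$. It is the pull-back of an ample $\mathbb Q$-line bundle on $\overline M$ (\cite{PX}).

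\subsection{Sources}
Let $X$ be a stable variety. Let $(\bar X,\bar\Delta)$ be its normalization with the conductor divisor, and let $(Y,\Delta_Y)\rightarrow(\bar X,\bar\Delta)$ be a crepant dlt modification. The strata of $Y$ are its components and the components of intersections of components of $\lfloor\Delta_Y\rfloor$. By adjunction, a stratum $S$ carries a boundary $\Delta_S$ such that $K_S+\Delta_S$ is the pull-back of $K_X$. We call $(S,\Delta_S)$ a {\bf source} of $X$ if no smaller stratum contained in $S$ has the same image in $\bar X$.

Two pairs are {\bf crepant birational} if there is a birational map between them under which their log canonical divisors have the same pull-back to a common resolution. By \cite[Theorem 4.45]{K1}, the crepant birational class of a source depends only on its image in $\bar X$.

Let $\X\rightarrow H$ be a stable family over a smooth variety. Spread out a dlt modification of the normalized geometric generic fibre. After replacing $H$ by a variety \'etale over it, we obtain finitely many families of pairs $({\cal S}_j,\Delta_j)\rightarrow H$ whose fibres over each $h\in H$ represent all the sources of $X_h$.

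\begin{lm}
\label{spread}
Let $H_*\subset H$ be the set of points $h$ such that $X_h$ has a source crepant birational to a given pair $(S,\Delta)$.

(1) If $H$ is a curve and $H_*$ is uncountable, then a source of the geometric generic fibre is crepant birational to $(S,\Delta)\times{\rm Spec}\,\overline{\mathbb C(H)}$.

(2) If $H_*$ is Zariski dense, and either $\dim S\leq1$ or $K_S+\Delta$ is big, then $H_*$ contains a dense Zariski open set.
\end{lm}
\pf (1) Choose a countable algebraically closed field $\mathbb K\subset\mathbb C$ over which $H$, the $({\cal S}_j,\Delta_j)$ and $(S,\Delta)$ are defined. A point of $H_*\setminus H(\mathbb K)$ gives an embedding $\mathbb K(H)\subset\mathbb C$ under which the generic fibre of some $({\cal S}_j,\Delta_j)$ becomes crepant birational to $(S,\Delta)$. By specialization, such an equivalence exists already over $\overline{\mathbb K(H)}$.

(2) One index $j$ serves for a dense subset of $H_*$. If $\dim S\leq1$, crepant birational pairs are isomorphic, and being isomorphic to a given curve with boundary is a constructible condition. If $K_S+\Delta$ is big, then $K_{{\cal S}_j}+\Delta_j$ is big and semiample over $H$. After shrinking $H$, the fibres of its ample model are the log canonical models of the fibres, and are crepant birational to them. The condition is then that the log canonical model be isomorphic to a fixed pair. Such isomorphisms preserve the ample log canonical class, so they form a scheme of finite type over $H$. Again the condition is constructible.
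\qed

\begin{prop}
\label{residue}
Let $\X\rightarrow T$ be a stable family over a smooth projective curve. If uncountably many fibres have a source crepant birational to $(S,\Delta)$, then $E$ is not ample.
\end{prop}
\pf Ampleness is preserved by finite base change. So we may assume that the dlt modification, the source and the equivalence in lemma \ref{spread}(1) are defined over $\mathbb C(T)$.

Choose a log resolution ${\cal Y}$ of the normalization of $\X$ and its conductor. We may require that its generic fibre dominates the dlt modification, isomorphically over the generic point of every stratum (\cite[Theorem 10.45]{K1}). Write the pull-back of $K_\X$ as $K_{\cal Y}+\Delta_{\cal Y}$, where $\Delta_{\cal Y}$ may have negative coefficients. The source determines a smooth stratum ${\cal S}\subset{\cal Y}$ that dominates $T$. Define $\Delta_{\cal S}$ by adjunction. By (F2), $({\cal Y},\Delta_{\cal Y}+{\cal Y}_s)$ is sub-log canonical for every $s\in T$. Hence so is $({\cal S},\Delta_{\cal S}+{\cal S}_s)$.

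The Poincar\'e residue identifies the pull-back of $L$ to ${\cal S}$ with $\O(m(K_{{\cal S}/T}+\Delta_{\cal S}))$. A local section of $E$ therefore gives a rational relative $m$-canonical form $\eta$ on ${\cal S}$ with ${\rm div}\,\eta+m\Delta_{\cal S}\geq0$. Transport $\eta$ to $S\times T$ by the birational equivalence. Since this is crepant on the generic fibre,
\[
\eta\in V\otimes\mathbb C(T),\qquad V=H^0(S,\lfloor m(K_S+\Delta)\rfloor).
\]
Let $x$ be a local parameter at a point $s$ where the section is defined. By sub-log canonicity, $\eta\otimes(dx/x)^m$ has a pole of order at most $m$ along every divisorial valuation. For the divisor $S\times\{s\}$, this says that $\eta$ has no pole at $s$. We obtain a homomorphism $E\rightarrow V\otimes\O_T$. It is non-zero because $L$ is relatively generated. An ample bundle admits no such homomorphism.
\qed

\section{Estimates for the \ke metrics}
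Our estimates have to be uniform near an arbitrary degeneration locus, but they need not be sharp. We first treat a single manifold.

\subsection{Diameter and heat kernel}
Let $X\subset\mathbb{CP}^N$ be a connected $n$-dimensional submanifold with $\O(1)|_X\cong K_X^m$. Let $\omega$ be its \ke form, with ${\rm Ric}\,\omega=-\omega$. Let $R$ be the diameter, $v=\int_X\omega^n$, and $\Box=-{\rm tr}_\omega\ddb$. In this subsection constants depend only on $n$, $N$, $m$ and $v$.

\begin{lm}
\label{diam}
If $\omega^n\leq\Lambda\,\omega_{FS}^n$ on $X$, with $\Lambda\geq1$, then $R\leq C(1+\sqrt{\log\Lambda})$.
\end{lm}
\pf Let $d=\deg X$. After a general unitary change of coordinates, each set $I$ of $n+1$ coordinates defines a finite morphism $p_I:X\rightarrow\mathbb{CP}^n$ of degree $d$. The Cauchy-Binet formula gives, on $X$,
\begin{equation}
\label{binet}
\omega_{FS}^n=\sum_I\left(\frac{|z_I|}{|z|}\right)^{2n+2}p_I^*\omega_{FS}^n\leq\sum_Ip_I^*\omega_{FS}^n.
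\end{equation}
Let $f$ be the distance function from a point, chosen so that $f(X)=[0,R]$. For $y\in\mathbb{CP}^n$, list the values of $f$ on $p_I^{-1}(y)$, with multiplicity, as $f_{I,1}(y)\leq\dots\leq f_{I,d}(y)$. These functions are continuous. Off the branch locus they are locally Lipschitz, being obtained from the $d$ branches of $f$ by taking maxima and minima.

Let $g$ be one of them, and let $l$ be a line not contained in the branch locus. We have $|df|_\omega\leq1$, and the Dirichlet integral on a curve is conformally invariant. Therefore
\[
\int_l dg\wedge d^cg\leq C\int_{p_I^{-1}(l)}\omega=C\,\frac{2\pi d}{m}.
\]
Finitely many points are removable for bounded functions of finite energy, so $g|_l\in W^{1,2}$. Trudinger's inequality on the sphere $l$ gives
\[
\int_l\int_l e^{c(g(y)-g(y'))^2}\leq C.
\]
Average this over all lines. An invariant probability measure on pairs of points of $\mathbb{CP}^n$ is determined by the law of $\rho=|\langle y,y'\rangle|^2\in[0,1]$. For two random points of a random line this law is uniform. For two independent points of $\mathbb{CP}^n$ it has density $n(1-\rho)^{n-1}\leq n$. So the same inequality holds on $\mathbb{CP}^n\times\mathbb{CP}^n$. Fixing a suitable $y'$, we find numbers $a_{I,j}$ with
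\begin{equation}
\label{gauss}
\int_{\mathbb{CP}^n}e^{c(f_{I,j}-a_{I,j})^2}\omega_{FS}^n\leq C.
\end{equation}

There are $q=d\binom{N+1}{n+1}$ of these numbers, so some $a\in[0,R]$ has distance at least $R/2q$ from all of them. We may assume $R>2q$. Let $U\subset X$ be the unit ball about a point where $f=a$. At each point of $p_I(U)$, we have $|f_{I,j}-a_{I,j}|\geq R/2q-1$ for some $j$. By (\ref{binet}) and (\ref{gauss}),
\[
\int_U\omega^n\leq C\Lambda\,e^{-c(R/2q-1)^2}.
\]
The Bishop-Gromov inequality gives $\int_U\omega^n\geq e^{-C(1+R)}$. Comparing the two bounds proves the lemma.
\qed

The first part of the next lemma is the heat kernel estimate that Schumacher used in \cite{S1}.

\begin{lm}
\label{heat}
Let $f\geq0$ be a smooth function on $X$.

(1) If $(\Box+1)\kappa=f$, then $\min\kappa\geq e^{-C(1+R)}\int_Xf\omega^n$.

(2) If $\Box f\leq af$ for a constant $a$, then $\max f\leq e^{a+C(1+R)}\int_Xf\omega^n$.
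\end{lm}
\pf Let $P_t$ be the kernel of $e^{-t\Box}$ with respect to $\omega^n$. For $1\leq t<t'$ the Harnack inequality of Li and Yau \cite{LY} gives
\[
P_t(x,y)\leq P_{t'}(x,y')\exp\left(C(t'-t)+\frac{CR^2}{t'-t}\right).
\]
Each function $P_t(x,\cdot)$ takes the value $1/v$ somewhere. Hence $P_1\leq e^{C(1+R)}$, and $P_t\geq e^{-C(1+R)}$ for $R+2\leq t\leq R+3$. Now (1) follows from $(\Box+1)^{-1}=\int_0^\infty e^{-t}e^{-t\Box}dt$. In (2), the function $e^{at}e^{-t\Box}f$ is non-decreasing in $t$, so $f\leq e^ae^{-\Box}f$.
\qed

\subsection{Uniform estimates in a family}
From here to the end of section 5, $\pi:\X\rightarrow B$ is a stable family over a projective manifold, smooth over $B\setminus D$. Constants may depend on the family.

Choose a very ample line bundle ${\cal A}$ on $B$ such that $L\otimes\pi^*{\cal A}$ embeds $\X$ in some $\mathbb{CP}^N$. The Fubini-Study metrics on these two bundles define a metric $h_0$ on $L$. For $b\notin D$, $h_0$ corresponds to a volume form $\Omega_b$ on $X_b$, with $\hat\omega_b=\ddb\log\Omega_b=\frac1m\omega_{FS}|_{X_b}$. The \ke form is given by
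\[
\omega_b=\hat\omega_b+\ddb\varphi_b,\qquad\omega_b^n=e^{\varphi_b}\Omega_b.
\]
Give $\O(D)$ a quotient of Fubini-Study metrics, scaled so that its canonical section satisfies
\[
\tau=-\log\|s_D\|^2\geq1.
\]
We write $f=o(\tau)$ if for each $\epsilon>0$ there is a $C_\epsilon$ with $|f|\leq\epsilon\tau+C_\epsilon$ everywhere over $B\setminus D$.

Apart from the \ke metric, all the data above are semialgebraic. By the {\L}ojasiewicz inequality (\cite[2.6]{BCR}), a continuous semialgebraic function on $\X\setminus\pi^{-1}(D)$ is bounded by $e^{C\tau}$.

\begin{prop}
\label{potential}
For $b\notin D$ we have ${\rm diam}(X_b,\omega_b)\leq C\sqrt\tau$. Moreover $\max|\varphi_b|=o(\tau)$.
\end{prop}
\pf Let $x_1,\dots,x_n$ be local holomorphic functions on $\X$. Then $(dx_1\wedge\dots\wedge dx_n)^m$ is a section of $L$ wherever $\pi$ is smooth. The remaining set has codimension at least two in the normal variety $\X$, so the section extends. It follows that $\hat\omega_b^n\leq C\Omega_b$. The maximum principle then gives $\varphi_b\leq C$. Since $\Omega_b\leq e^{C\tau}\hat\omega_b^n$, lemma \ref{diam} gives the bound on the diameter.

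Next we bound $J(b)=\int_{X_b}\Omega_b$, using Viehweg's device of fibre products. By (F2), the $p$-fold fibre product of $\X$ over $B$ is klt. A continuous metric on a multiple of its canonical bundle therefore defines a finite measure. This means that
\[
\int_BJ^p<\infty\quad\mbox{for every }p\geq1.
\]
To differentiate $J$, lift a unit tangent vector of $B$ to a vector field $\tilde u$ along the fibre, orthogonal to the fibre for $\omega_{FS}$. The ratio ${\cal L}_{\tilde u}\Omega/\Omega$ is continuous and semialgebraic, so $|d\log J|\leq e^{C\tau}$. Hence $J\geq J(b)/2$ on a ball of radius $e^{-C\tau(b)}$ about $b$. We get $J(b)^p\leq C_pe^{C\tau(b)}$, with $C$ independent of $p$. Thus $\log J\leq\epsilon\tau+C_\epsilon$.

Finally, $\Box e^{-\varphi_b}\leq ne^{-\varphi_b}$ and $\int e^{-\varphi_b}\omega_b^n=J(b)$. Lemma \ref{heat}(2) gives $-\varphi_b\leq C\sqrt\tau+\log J$.
\qed

\noindent{\bf Remark:} Sharper bounds on the potential, of order $\log\tau$, are proved by barrier arguments in \cite{DGG,SSW}. We included the argument above because it is short and is all that we need.

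\section{\wpn metric and direct images}
For a tangent vector $u$ of the base of a smooth family, let $A$ be the harmonic representative of its Kodaira-Spencer class. The \wpn norm is $|u|_{WP}^2=\int|A|^2\omega^n$. Its form $\omega_{WP}$ is smooth, closed and semipositive.

\subsection{A Schwarz lemma}
The following proposition is a consequence of the work of Schumacher \cite{S1,S2} and of To and Yeung \cite{TY}. We recall the argument, because we need the constant to be independent of the family.

\begin{prop}
\label{schwarz}
For any smooth family of canonically polarized manifolds over $\mathbb D$,
\[
\left|\frac{\partial}{\partial s}\right|_{WP}^2\leq\frac{C(n)\,v}{(1-|s|^2)^2}.
\]
\end{prop}
\pf Let $\theta$ denote multiplication by the Kodaira-Spencer class of $\partial/\partial s$ on $\bigoplus_pH^p(X_s,\Lambda^pT_{X_s})$. We view the $p$-th summand as the space of harmonic $(n-p,p)$-forms with values in $K^{-1}$, with its $L^2$ norm. Off a discrete subset of $\mathbb D$ these spaces form holomorphic vector bundles. There, Schumacher's curvature estimate (\cite{S1,S2}) says that a non-vanishing holomorphic section $\nu$ of one of them satisfies
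\[
\partial_s\partial_{\bar s}\log\|\nu\|^2\geq\frac{\|\theta^*\nu\|^2-\|\theta\nu\|^2}{\|\nu\|^2}.
\]
Put $N_p=\|\theta^p1\|^2$, so that $N_0=v$, $N_1=|\partial/\partial s|_{WP}^2$ and $N_{n+1}=0$. The $N_p$ are locally bounded on all of $\mathbb D$, since harmonic projection decreases norms. Enlarge the discrete set so that, off it, $N_1,\dots,N_q$ are positive and $N_{q+1}=0$. We may assume $q\geq1$. As in \cite{TY}, the Cauchy-Schwarz inequality gives $\|\theta^*\theta^p1\|^2\geq N_p^2/N_{p-1}$. Hence
\begin{equation}
\label{recursion}
\partial_s\partial_{\bar s}\log N_p\geq\frac{N_p}{N_{p-1}}-\frac{N_{p+1}}{N_p},\qquad1\leq p\leq q.
\end{equation}
Let $g_p=(N_p/v)^{1/p}$. Take $a_0=a_1=1$, and choose $a_2,a_3,\dots$ successively so that $(a_p/a_{p+1})^{p+1}\leq\frac12(a_{p-1}/a_p)^{p-1}$. Let $g=\max_{1\leq p\leq q}a_pg_p$. At a point where $g=a_pg_p$,
\[
\frac{N_p}{N_{p-1}}\geq\left(\frac{a_{p-1}}{a_p}\right)^{p-1}g_p,\qquad\frac{N_{p+1}}{N_p}\leq\left(\frac{a_p}{a_{p+1}}\right)^{p+1}g_p.
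\]
So (\ref{recursion}) gives $\partial_s\partial_{\bar s}\log g_p\geq\delta g$ at that point, with $\delta=\delta(n)>0$.

Fix $\rho<1$ and let $s_j$ be the exceptional points with $|s_j|\leq\rho$. The function
\[
g\,(\rho^2-|s|^2)^2\prod_j|(s-s_j)/2|^\epsilon
\]
attains its maximum on $|s|\leq\rho$ at an interior point that is not exceptional. Choose $p$ with $g=a_pg_p$ there. The point remains a maximum when $g$ is replaced by $a_pg_p$, so $\delta g\leq2\rho^2(\rho^2-|s|^2)^{-2}$ at it. The maximum is therefore at most $2/\delta$. Let $\epsilon\rightarrow0$ and $\rho\rightarrow1$, and use $g\geq g_1$ and the continuity of $N_1$.
\qed

\subsection{The metrics on $E$ and $\lambda$}
Let $W$ be a vector bundle on $B$, with a smooth Hermitian metric over $B\setminus D$ of curvature $\Theta$. We call the metric {\bf slow} if the following two conditions hold.

\medskip
(a) $\log(\|\xi\|/\|\xi\|_0)=o(\tau)$ uniformly in $\xi\neq0$, where $\|\cdot\|_0$ is a Hermitian metric that is smooth on all of $B$.

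(b) The operator norm of $\Theta(u,\bar u)$ is at most $e^{C\sqrt\tau}|u|_{WP}^2$.

\medskip
\noindent Duals and exterior powers of slow metrics are slow. The \ke volume forms define the metric $h_0e^{-m\varphi}$ on $L$ over $B\setminus D$. It induces the $L^2$ metric $\|\sigma\|^2=\int_{X_b}|\sigma|^2\omega_b^n$ on $E$, and the Deligne metric on $\lambda$.

\begin{prop}
\label{slow}
(1) The metric on $E$ is slow, and
\begin{equation}
\label{lower}
\langle\Theta(u,\bar u)\sigma,\sigma\rangle\geq e^{-C\sqrt\tau}|u|_{WP}^2\|\sigma\|^2.
\end{equation}

(2) The metric on $\lambda$ is slow. Its Chern form is $c_0\,\omega_{WP}$, where $c_0>0$ depends only on $n$ and $m$. The extension of this form by zero across $D$ is a closed current representing $c_1(\lambda)$.
\end{prop}
\pf Let $\kappa$ be the solution of $(\Box+1)\kappa=|A|^2$ on $X_b$. By \cite{S1}, $\kappa$ is the curvature of $K_{\X/B}$ evaluated on the horizontal lift of $u$. Note that $\int\kappa\,\omega_b^n=|u|_{WP}^2$. Berndtsson's formula \cite[Theorem 1.2]{Be}, applied to the line bundle $K_{\X/B}^{m-1}$, gives
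\[
(m-1)\int\kappa|\sigma|^2\omega_b^n\leq\langle\Theta(u,\bar u)\sigma,\sigma\rangle\leq\int\left((m-1)\kappa+|A|^2\right)|\sigma|^2\omega_b^n.
\]
Proposition \ref{potential} and lemma \ref{heat}(1) give $\kappa\geq e^{-C\sqrt\tau}|u|_{WP}^2$, which proves (\ref{lower}). Since $\Box|\sigma|^2\leq mn|\sigma|^2$, lemma \ref{heat}(2) gives
\begin{equation}
\label{sup}
v^{-1}\|\sigma\|^2\leq\max|\sigma|^2\leq e^{C\sqrt\tau}\|\sigma\|^2.
\end{equation}
This proves (b). For (a), consider $\max_{X_b}|\sigma|_{h_0}$ as a function on the unit sphere bundle of $(E,\|\cdot\|_0)$ over all of $B$. It is bounded. It is positive because the fibres are reduced, and lower semicontinuous because $\pi$ is open. Hence $\max_{X_b}|\sigma|_{h_0}\sim\|\sigma\|_0$. Now (a) follows from (\ref{sup}) and $\varphi=o(\tau)$.

The Deligne metric of $h_0$ is continuous on $B$, by Moriwaki's theorem \cite{Mo}. Passing to $h_0e^{-m\varphi}$ changes its logarithm by a constant multiple of
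\[
\sum_{j=0}^n\int_{X_b}\varphi_b\,\omega_b^j\wedge\hat\omega_b^{n-j}=o(\tau).
\]
The Chern form of the new metric is the fibre integral of the $(n+1)$-st power of the Chern form of $L$. This is $c_0\,\omega_{WP}$, because $\int\kappa\,\omega_b^n=|u|_{WP}^2$. The local weights are thus plurisubharmonic off $D$ and are $o(\tau)$. They extend to plurisubharmonic functions with zero Lelong numbers. So the curvature current has no mass on $D$.
\qed

\section{Pushing a curve off the boundary}
In this section we prove theorems \ref{ample} and \ref{negative}. Throughout, $r>0$ is small and $\ell=\log(1/r)$.

\subsection{A continuity estimate}
\begin{lm}
\label{holder}
Let $W$ have a slow metric. Suppose that $W$ is trivialized over a coordinate chart in which $D=\{z_1\cdots z_k=0\}$. Let $b,b'$ lie in a fixed compact subset of the chart, and let $\xi\in W_b$, $\xi'\in W_{b'}$. Assume that
\[
|z_i(b)|\sim r,\quad z_i(b')=z_i(b)(1+O(r))\quad(i\leq k),\qquad z_j(b')=z_j(b)+O(r)\quad(j>k),
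\]
and that $|\xi|\sim1$ and $\xi'=\xi+O(r)$ in the trivialization. Then
\[
\log\|\xi'\|^2-\log\|\xi\|^2=O(r^{1/4}).
\]
\end{lm}
\pf Interpolate linearly in the coordinates $\log z_1,\dots,\log z_k,z_{k+1},\dots$ and in the trivialization. With $\zeta_0=Cr$ and $C$ large, this gives a holomorphic disc $\psi:\mathbb D\rightarrow B\setminus D$ and a holomorphic section $\xi(\zeta)$ of $\psi^*W$. They take the values $(b,\xi)$ at $0$ and $(b',\xi')$ at $\zeta_0$. On the disc we have $\tau\leq C\ell$ and $|\xi(\zeta)|\leq C$.

Put $M=r^{-1/12}$. By slowness and proposition \ref{schwarz}, for small $r$ the curvature of $\psi^*W$ is at most $M$ on $|\zeta|\leq1/2$. Also $\|\xi(\zeta)\|\leq M$ and $\|\xi(0)\|\geq1/M$. In the unitary frame obtained by radial parallel transport from $0$, the connection form is bounded by $CM$ on $|\zeta|\leq1/2$. In this frame the section is a vector-valued function $\Phi$ with $|\Phi|\leq M$ and $|\bar\partial\Phi|\leq CM^2$. The Cauchy-Pompeiu formula gives
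\[
|\Phi(\zeta_0)-\Phi(0)|\leq CM^2|\zeta_0|^{1/2}\leq CM^3r^{1/2}|\Phi(0)|=Cr^{1/4}|\Phi(0)|.
\]
\qed

\subsection{Construction of the local displacements}
Assume the hypotheses of theorem \ref{ample}, and put $d_i=\deg\gamma^*\O(D_i)\geq0$. Fix $s_0\in T$. Let $\Sigma\subset T$ be the finite set consisting of $s_0$ and the points that map to the components of $D$ other than $D_1,\dots,D_k$.

Cover $T$ by finitely many small discs $U_\alpha$, so that each point of $\Sigma$ lies in one disc and outside the closures of the others. We also require that $\gamma(\bar U_\alpha)$ lies in a polydisc with coordinates $z^\alpha$, in which $D_i=\{z_i^\alpha=0\}$ for $i\leq k$. Let $\{\rho_\alpha\}$ be a partition of unity subordinate to the cover.

The line bundle $\gamma^*\O(D_i)(-d_is_0)$ has degree zero, so it carries a flat unitary connection. Since $d_i\geq0$, its flat unit frames give {\it holomorphic} sections $\sigma_{i\alpha}$ of $\gamma^*\O(D_i)$ near $\bar U_\alpha$. They vanish at most at $s_0$. On overlaps, $\sigma_{i\alpha}=e^{\sqrt{-1}\theta_i}\sigma_{i\beta}$ with $\theta_i=\theta_{i\alpha\beta}$ real and locally constant. This is the only place where the degree assumption is used.

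View $\sigma_{i\alpha}$ as a normal vector to $D_i$, and put $g_{i\alpha}=dz_i^\alpha(\sigma_{i\alpha})$. For $w$ in the torus $|w_1|=\dots=|w_k|=r$, define a holomorphic map $\gamma_\alpha^w:U_\alpha\rightarrow B$ by
\begin{equation}
\label{push}
z_i^\alpha=w_i\,g_{i\alpha}(s)\quad(i\leq k),\qquad z_j^\alpha=z_j^\alpha(\gamma(s))\quad(j>k).
\end{equation}
We write ${\rm Av}$ for the average over this torus. If $k=0$, then $\gamma_\alpha^w=\gamma$.

A local equation of $D$ pulls back under $\gamma_\alpha^w$ to $w_1\cdots w_k\,G_\alpha^w(s)$. As $r\rightarrow0$, the holomorphic functions $G_\alpha^w$ converge uniformly near $\bar U_\alpha$ to a function whose zeros lie in $\Sigma$. In particular
\begin{equation}
\label{tau}
\tau\circ\gamma_\alpha^w=2k\ell-\log|G_\alpha^w|^2+O(1).
\end{equation}

Let $W$ be a bundle with a slow metric of Griffiths seminegative curvature, and trivialize it over each polydisc. Let $F\subset\gamma^*W$ be a line subbundle, with holomorphic frames $\xi_\alpha$ near $\bar U_\alpha$. Let $\xi_\alpha^w(s)$ be the vector over $\gamma_\alpha^w(s)$ that has the same components as $\xi_\alpha(s)$ in the $\alpha$-th trivialization. Put
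\[
u_\alpha^w=\log\|\xi_\alpha^w\|^2.
\]
This function is subharmonic off the zeros of $G_\alpha^w$. By condition (a) and (\ref{tau}), it extends subharmonically across them.

\begin{prop}
\label{degree}
As $r\rightarrow0$,

(1) $\displaystyle{\rm Av}\sum_\alpha\int_{U_\alpha}\rho_\alpha\,dd^cu_\alpha^w=-\deg F+O(r^{1/4})$;

(2) the mass of $dd^cu_\alpha^w$ on $\{|G_\alpha^w|\leq r^2\}$ tends to zero, uniformly in $w$.
\end{prop}
\pf (1) Let $s\in U_\alpha\cap U_\beta$, and put $w_i'=e^{\sqrt{-1}\theta_i}w_i$. Write $z_i^\beta=e_iz_i^\alpha$ with $e_i$ a unit. Then $e_i(\gamma(s))g_{i\alpha}=e^{\sqrt{-1}\theta_i}g_{i\beta}$, and so
\[
z_i^\beta(\gamma_\alpha^w(s))=w_i'\,g_{i\beta}(s)(1+O(r))\qquad(i\leq k).
\]
The other $\beta$-coordinates of $\gamma_\alpha^w(s)$ and $\gamma_\beta^{w'}(s)$ differ by $O(r)$. In the $\beta$-th trivialization, $\xi_\alpha^w=(\xi_\alpha/\xi_\beta)\,\xi_\beta^{w'}+O(r)$. The closure of the overlap misses $\Sigma$. Hence $|g_{i\beta}|\sim1$ on it, and near its image $D$ consists only of $D_1,\dots,D_k$. Lemma \ref{holder} gives
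\[
u_\alpha^w-u_\beta^{w'}=\log|\xi_\alpha/\xi_\beta|^2+O(r^{1/4}).
\]
The rotation $w\mapsto w'$ preserves the average. So the functions
\[
f_\alpha={\rm Av}\,u_\alpha^w-\log\|\xi_\alpha\|_0^2
\]
satisfy $f_\alpha-f_\beta=O(r^{1/4})$ on overlaps. The forms $dd^c\log\|\xi_\alpha\|_0^2$ patch together and have integral $-\deg F$. Since $\sum_\alpha dd^c\rho_\alpha=0$, the remaining term is
\[
\sum_\alpha\int\rho_\alpha\,dd^cf_\alpha=\sum_\alpha\int f_\alpha\,dd^c\rho_\alpha=\sum_{\alpha,\beta}\int\rho_\beta(f_\alpha-f_\beta)\,dd^c\rho_\alpha=O(r^{1/4}).
\]

(2) Let $x=-\log|G_\alpha^w|$. Let $\chi\geq0$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. We have $|G_\alpha^w|\geq c$ near $\partial U_\alpha$. So for small $r$, the function $\chi(x/\ell)$ is smooth and has compact support in $U_\alpha$. As $x$ is harmonic where it is finite, the mass in question is at most
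\[
\int\chi(x/\ell)\,dd^cu_\alpha^w=\ell^{-2}\int u_\alpha^w\,\chi''(x/\ell)\,dx\wedge d^cx.
\]
The last integrand is supported in $\{\ell\leq x\leq2\ell\}$. There $|u_\alpha^w|=o(\ell)$, by (a) and (\ref{tau}). By Rouch\'e's theorem, $G_\alpha^w$ takes each small value a bounded number of times. Hence the integral of $dx\wedge d^cx$ over this region is $O(\ell)$, and the mass is $o(1)$.
\qed

\noindent{\bf Proof of theorem \ref{ample}:} Put
\[
a(r)={\rm Av}\sum_\alpha\int_{\{|G_\alpha^w|>r^2\}}\rho_\alpha\,(\gamma_\alpha^w)^*\omega_{WP}.
\]
Apply proposition \ref{degree} to $W=\lambda^{-1}$ and $F=\gamma^*W$. By proposition \ref{slow}(2), it gives $c_0\,a(r)\rightarrow\deg\gamma^*\lambda$. This degree is positive by (F3), because the family over $T$ is not isotrivial. So $a(r)\geq c$ for small $r$.

Now let $Q$ be a quotient bundle of $\gamma^*E$ of rank $q\geq1$. Apply proposition \ref{degree}(1) to $W=\Lambda^qE^*$ and $F=\det Q^*$. The measures $dd^cu_\alpha^w$ are non-negative. On $\{|G_\alpha^w|>r^2\}$ we have $\tau\leq C\ell$ by (\ref{tau}), and there (\ref{lower}) gives
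\[
dd^cu_\alpha^w\geq e^{-C\sqrt\ell}\,(\gamma_\alpha^w)^*\omega_{WP}.
\]
Consequently
\[
\deg Q\geq c\,e^{-C\sqrt\ell}-C\,e^{-\ell/4},
\]
and the right side is positive for large $\ell$. Thus every quotient bundle of $\gamma^*E$ has positive degree. By Hartshorne's criterion \cite{Ha}, $\gamma^*E$ is ample. Finally, $\X\times_BT$ embeds in $\mathbb P(\gamma^*E)$, and $\O(1)$ restricts to $L$.
\qed

\noindent{\bf Proof of theorem \ref{negative}:} By proposition \ref{residue}, $\gamma^*E$ is not ample. So the degree assumption of theorem \ref{ample} fails.
\qed

\section{Families over a fixed curve}
To apply theorem \ref{ample} to a family over $\Gamma\times T$, we must compactify it without blowing up the base. A blow-up at a corner would make the normal bundle of $\{o\}\times\bar T$ negative.

\subsection{Extension over the corners}
Let $e$ be a common multiple of the orders of the automorphism groups of the objects of $\overline{\cal M}$. For families of curves, the next proposition is a case of the extension theorem of de Jong and Oort \cite{dJO}.

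\begin{prop}
\label{extend}
Let $\X\rightarrow\Gamma\times T$ be a smooth family of canonically polarized manifolds. Let $\bar\Gamma'\rightarrow\bar\Gamma$ and $\bar T'\rightarrow\bar T$ be finite covers by smooth curves, whose ramification indices over $\bar\Gamma\setminus\Gamma$ and $\bar T\setminus T$ are divisible by $e$. Then the pulled-back family extends to a stable family over $\bar\Gamma'\times\bar T'$.
\end{prop}
\pf Put $P=\bar\Gamma\times\bar T$. We first show that the moduli map extends to a morphism $P\rightarrow\overline M$.

Apply proposition \ref{schwarz} to the universal covers of the coordinate discs and punctured discs near a boundary point of $P$. It shows that $\omega_{WP}$ is bounded there by a multiple of a product of Poincar\'e metrics. So its mass in a ball of radius $\epsilon$ is $O(\epsilon^2/|\log\epsilon|)$. By the Skoda-El Mir theorem, its extension by zero is a closed positive current $\tilde\omega$ on $P$. All Lelong numbers of $\tilde\omega$ vanish.

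By (F1), there are a smooth projective surface $B$ and a generically finite surjection $\rho:B\rightarrow P$ such that the pulled-back family extends to a stable family over $B$. Let $D$ be the preimage of the boundary of $P$. Pull-back by a map of generically maximal rank increases Lelong numbers by at most a bounded factor (\cite{Fa}). So $\rho^*\tilde\omega$ has zero Lelong numbers, and has no mass on $D$. By proposition \ref{slow}(2),
\[
c_1(\lambda)=c_0\,\rho^*[\tilde\omega].
\]
Thus $\lambda$ has degree zero on every curve contracted by $\rho$. By (F3), these curves are also contracted in $\overline M$. The image of $B$ in $P\times\overline M$ is the closure of the graph of the moduli map. It is therefore finite and birational over $P$, hence isomorphic to $P$.

Next we lift the map to the stack. Over a small analytic neighbourhood of a point of $\overline M$, the stack is a quotient $[Z/G]$, where $Z$ carries a stable family and $|G|$ divides $e$. Take a small polydisc about a boundary point of $P$, and remove the boundary. Over this set, the family gives a $G$-torsor with an equivariant map to $Z$. The base change kills the monodromy of the torsor. So locally on $\bar\Gamma'\times\bar T'$, and away from the boundary, the family is induced by a holomorphic map to $Z$. This map is bounded, because $Z\rightarrow Z/G$ is finite and the map to $Z/G$ extends. By Riemann's theorem it extends as well.

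The local extensions of the family glue uniquely, since schemes of isomorphisms are finite over the base. The resulting family has relatively ample canonical divisor, so it is algebraic by GAGA.
\qed

Covers as in the proposition exist and can be taken cyclic: adjoin an $e$-th root of a rational function with a simple zero at each boundary point.

\subsection{Rigidity and finiteness}
\noindent{\bf Proof of theorem \ref{rigid}:} Extend the family over $B=\bar\Gamma'\times\bar T'$ by proposition \ref{extend}. Let $D$ be the boundary, and let $o'\in\bar\Gamma'$ lie over $o$. For $s'\in\bar T'$ over a point $s\in T$, the fibre at $(o',s')$ is the stable limit of $\X_s$ at $o$.

The only component of $D$ that can contain the curve $\{o'\}\times\bar T'$ is this curve itself, and its self-intersection is zero. By theorem \ref{negative}, the family over it is isotrivial. So $\lambda$ has degree zero on it, and hence on $\{y\}\times\bar T'$ for every $y\in\bar\Gamma'$. By (F3), the moduli map $\Gamma\times T\rightarrow\overline M$ does not depend on $s$.

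The maps from local charts of $\overline{\cal M}$ to $\overline M$ have discrete fibres. So the local classifying maps of the original family do not depend on $s$ either. It follows that $\partial/\partial s$ lifts holomorphically to $\X$, locally over $\Gamma\times T$. The lifts are unique, because the fibres have no holomorphic vector fields. Transport along a path in $T$ then gives a biholomorphism $\X_s\rightarrow\X_{s'}$ over $\Gamma$, for any $s,s'\in T$. It is a holomorphic section of the finite $\Gamma$-scheme of isomorphisms, and so it is algebraic.
\qed

\noindent{\bf Proof of theorem \ref{finite}:} Part (1) follows from (2), applied with $S$ a point and with each of the finitely many $o\in\bar\Gamma\setminus\Gamma$. Suppose that there are infinitely many families as in (2).

Fix a cyclic cover $\bar\Gamma'\rightarrow\bar\Gamma$ as above, and a point $o'$ over $o$. Let $\Gamma'$ be the preimage of $\Gamma$. By proposition \ref{extend}, applied to a constant deformation, each family gives a morphism $\bar\Gamma'\rightarrow\overline{\cal M}$. A family over $\Gamma$ is determined by its generic fibre, and hence by its pull-back together with the action of the Galois group. There are finitely many such actions, because automorphism groups are finite. So we still have infinitely many non-isomorphic families over $\Gamma'$.

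These families are bounded (\cite{KL}). In the present setting one can see this as follows. By proposition \ref{slow}(2), the degree of $\lambda$ on $\bar\Gamma'$ is $c_0\int\omega_{WP}$. By proposition \ref{schwarz}, this is at most a fixed multiple of the hyperbolic area of $\Gamma'$ with three points removed. By (F3), the maps $\bar\Gamma'\rightarrow\overline M$ thus lie in a scheme of finite type. Moreover ${\rm Hom}(\bar\Gamma',\overline{\cal M})$ is of finite type over ${\rm Hom}(\bar\Gamma',\overline M)$ (\cite{Ol}). So there are a scheme $H$ of finite type and a morphism $\bar\Gamma'\times H\rightarrow\overline{\cal M}$ in which all our families occur.

Choose one point of $H$ for each of the infinitely many isomorphism classes. Replace $H$ by a smooth dense open subset of a positive-dimensional component of the Zariski closure of these points. Smoothness over $\Gamma'\times\{h\}$ is a constructible condition on $h$, and it holds on a dense set. So after shrinking $H$, the family is smooth over $\Gamma'\times H$. By lemma \ref{spread}(2), we may also assume that every fibre over $\{o'\}\times H$ has a source crepant birational to $(S,\Delta)$.

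Let $T$ be the normalization of an irreducible curve in $H$ through two of the chosen points. Theorem \ref{rigid}, applied over $\Gamma'\times T$, shows that the two corresponding families are isomorphic. This is a contradiction.
\qed

\noindent{\bf Example:} Let ${\cal C}\rightarrow\Gamma$ be a smooth family of curves of genus at least two, with a singular stable limit at $o$. Let $Z$ be a canonically polarized manifold of dimension $e$, where $0<e\leq n$. Take the product of $Z$ with the $(n-e)$-fold fibre power of ${\cal C}$. The stable limit at $o$ has $Z$ as its source of smallest dimension. Varying $Z$ in its moduli space gives infinitely many families over $\Gamma$. So a source of positive dimension does have to be prescribed in theorem \ref{finite}.

\medskip
\noindent{\bf Remark:} The restriction on $(S,\Delta)$ in theorem \ref{finite}(2) enters only through the constructibility statement in lemma \ref{spread}(2). For other sources we obtain the rigidity of theorem \ref{rigid}, but we do not claim finiteness. Note also that theorem \ref{rigid} concerns deformations along which the source is preserved. We have not proved that the sources of a single member must deform with the family.

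\end{document}
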